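\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
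\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\num}{\mathrm{num}}
\begin{document}

\title[Classes of bounded self-intersection]{Algebraic classes of bounded self-intersection on abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a polarized abelian scheme over a variety over $\overline{\mathbb F}_p$. Suppose that the slopes of each fibre lie in $[1/4,3/4]$ or take at most two values. We prove that the integral algebraic classes of bounded self-intersection on the fibres, in any codimension, all become monodromy invariant on a single scheme which is finite over the base. This is an analogue in characteristic $p$ of the theorem of Cattani, Deligne and Kaplan on Hodge loci.

The classes need not lift to characteristic zero, and no bound is known for the degrees of the cycles representing them. The proof uses the standard conjecture of Hodge type to control them by endomorphisms of an auxiliary abelian scheme.
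\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The standard conjecture of Hodge type gives a Euclidean norm on algebraic classes. This paper studies how the classes of bounded norm are distributed in a family of abelian varieties in characteristic $p$.

Let $k=\overline{\mathbb F}_p$ and let $A$ be an abelian variety of dimension $g$ over $k$, polarized by an ample divisor $L$. We write $\cZ^r_\num(A)_\Q$ for the space of cycles of codimension $r$ modulo numerical equivalence. A class $\alpha$ in this space is called \emph{integral} if it lies in the natural lattice of $\ell$-adic cohomology for all $\ell\neq p$, and in that of crystalline cohomology. Every cycle with coefficients in $\Z$ has an integral class.

The polarization defines a quadratic form $\|\alpha\|^2$ for which the Lefschetz decomposition is orthogonal. On primitive classes it is
\[
\|\alpha\|^2=\kappa\cdot(-1)^r\,\alpha\cdot\alpha\cdot L^{g-2r},
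\]
with $\kappa>0$ depending only on $g$, $r$ and the degree of $L$. By bounded self-intersection we mean that $\|\alpha\|$ is bounded.

\subsection*{Historical background}
Consider a smooth projective family over $\C$. Cattani, Deligne and Kaplan proved that the integral Hodge classes of bounded self-intersection on its fibres are parametrized by an algebraic variety, finite over the base \cite{CDK}. Their theorem is one of the main pieces of evidence for the Hodge conjecture. It rests on the Hodge--Riemann relations and on the analysis of the period map.

In characteristic $p$ there is no such period map. For divisors the analogous statement is classical, because the Hodge index theorem and Riemann--Roch turn a bound on the norm into a bound on degrees, and Hilbert schemes then apply. In higher codimension even the positivity of $\|\cdot\|^2$ was long unknown. Ancona proved it for abelian fourfolds \cite{Anc}. The Hodge conjecture for CM abelian varieties has recently been established \cite{OAI1}. By theorems of Milne \cite{Mil99,Mil02}, it gives both positivity and the Tate conjecture for all abelian varieties over $k$; see \cite{Mil26} for an account.

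These results concern one fibre at a time. They give no bound on the degrees of the cycles as the fibre varies. Every fibre over $k$ has complex multiplication, so there may be extra classes on all fibres, and it is natural to ask whether the short ones are organized in algebraic families.

\subsection*{Main results}
Let $S$ be a scheme of finite type over $k$ and let $A\to S$ be a polarized abelian scheme. Fix an integer $r\geq1$ and a real number $M$. We call \emph{short class} a pair $(s,\alpha)$, where $s\in S(k)$ and $\alpha\in\cZ^r_\num(A_s)_\Q$ is integral with $\|\alpha\|\leq M$. The complex case suggests the following.

\begin{conj}\label{conj}
There is a finite morphism $Y\to S$, with $Y$ normal, such that every short class $(s,\alpha)$ is fixed by $\pi_1(Y,y)$ for some $y\in Y(k)$ above $s$.
\end{conj}

Here $\pi_1(Y,y)$ acts on the $\ell$-adic cohomology of $A_s$ for every $\ell\neq p$. The scheme $Y$ need not be connected or dominate $S$. Our main result proves the conjecture under a condition on the Newton polygon.

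\begin{theorem}\label{main}
Conjecture \ref{conj} holds for the short classes on those fibres whose slopes lie in $[1/4,3/4]$ or take at most two values.
\end{theorem}

In small codimension we obtain more. Let $w(A_s)$ be the difference between the largest and the smallest slope of $A_s$. A \emph{family} of algebraic classes on a scheme $Y$ over $S$ is a collection $(\alpha_y)_{y\in Y(k)}$ of algebraic classes which have a common denominator and form a section of the $\ell$-adic local system for every $\ell\neq p$.

\begin{theorem}\label{families}
There are a finite morphism $Y\to S$ and a family of algebraic classes $(\alpha_y)$ on $Y$ with the following property. Let $(s,\alpha)$ be a short class such that $r\cdot w(A_s)\leq 1$ or $A_s$ has at most two slopes. Then $\alpha=\alpha_y$ for some $y$ above $s$.
\end{theorem}

Theorem \ref{main} implies a Northcott property for the classes which do not deform.

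\begin{corollary}\label{northcott}
Suppose that $S$ is normal and irreducible, and that the slopes of the generic fibre lie in $[1/4,3/4]$ or take at most two values. Then the points carrying a short class with infinite monodromy orbit are not Zariski dense in $S$. If $S$ is a curve, there are only finitely many of them.
\end{corollary}

\begin{remark}
Theorem \ref{main} covers ordinary abelian varieties, all abelian varieties of $p$-rank zero and dimension at most five, and the powers of any of these. In particular it covers the fourfolds with non-liftable classes constructed in \cite[Appendix A]{Anc}. We do not prove Conjecture \ref{conj} in general. For instance, fourfolds of $p$-rank one, two or three are not covered.
\end{remark}

\subsection*{Idea of the proof}
A class of codimension $r$ can be read as an endomorphism of $H^1(A)^{\otimes r}$. If this tensor power were the $H^1$ of an abelian scheme $B$, short classes would be endomorphisms of $B$ of bounded degree, and these form a finite scheme. We construct such a $B$, after extending coefficients to a CM field $E$ and twisting by an object of rank one.

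Over $\C$, take $r$ Hodge structures of weight one with an action of $E$. Their tensor product over $E$ is a twist of a Hodge structure of weight one, provided that at each embedding of $E$ at most one factor has two Hodge types. This observation is behind Mumford's fourfolds \cite{Mum} and van Geemen's half twists \cite{vG}. It cannot be applied to $r$ copies of one non-constant family.

In characteristic $p$, an inseparable isogeny can move Hodge numbers from one embedding of $E$ to another. This is the mechanism of exotic Hecke correspondences \cite{Hel,XZ,CT,vHS}. When $r\cdot w\leq 1$ there is enough room to find $r$ abelian varieties, all isogenous to $A\otimes\cO_E$, which use disjoint sets of embeddings. We lift them independently, form the tensor product in characteristic zero, and reduce it. The class itself is never lifted.

To reach every codimension when $w\leq 1/2$, we attach to a class $\alpha$ a tensor of degree four. Positivity shows that this tensor is short and that its kernel is the Lie algebra of the stabilizer of $\alpha$. So the case $r=2$ makes this Lie algebra vary in a local system. Semicontinuity of Newton polygons then shows that its invariants have trivial monodromy.

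\subsection*{Organisation of the paper}
Section \ref{secinputs} collects the results on algebraic classes that we use. Section \ref{secsignature} constructs the isogenies and Section \ref{sectensor} the tensor product. Theorem \ref{families} is proved in Section \ref{secnarrow} when $r\cdot w\leq1$ and in Section \ref{sectwo} when there are two slopes. Section \ref{secend} deduces Theorem \ref{main} and its corollary. Appendix \ref{examples} shows that both conditions in the definition of a short class are needed.

\section{Conventions}

\begin{enumerate}
\item We fix $\Qbar\subset\C$ and a place of $\Qbar$ above $p$, with valuation ring $\overline R$ and residue field $k$. The letter $K$ denotes a number field in $\Qbar$, which is enlarged whenever needed, and $R=K\cap\overline R$. A \textbf{level structure} is a full level structure of a fixed level which is at least $3$ and prime to $p$.

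\item For an abelian variety $A$ over $k$, we write $H(A)$ for its first cohomology group in any of the \textbf{realizations}: $\ell$-adic for $\ell\neq p$, or crystalline. Each has a natural lattice. Over $\C$ the same symbol denotes rational Betti cohomology.

\item A \textbf{tensor} on abelian varieties $A_1,\dots,A_n$ is an element of a tensor product of spaces $H(A_i)$ and of equally many duals. It is \textbf{algebraic} if it comes from a cycle with rational coefficients on a product of the $A_i$. An algebraic tensor is \textbf{integral} if all its realizations lie in the natural lattices. We let $\cE_r(A)$ be the $\Q$-algebra of algebraic endomorphisms of $H(A)^{\otimes r}$.

\item Given abelian schemes over a scheme $Y$ of finite type over $k$, a \textbf{family} of tensors is a collection $(t_y)_{y\in Y(k)}$ of algebraic tensors satisfying two conditions. Some integer $n\geq1$ makes all the $nt_y$ integral, and for each $\ell\neq p$ the $t_y$ are the stalks of a section of the corresponding $\ell$-adic local system. Families are stable under pullback, tensor product and composition. A quasi-isogeny over $Y$ defines a family.

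\item A polarization gives a perfect pairing on each tensor space. For an algebraic map $f$ between two tensor spaces of the same weight, $f^\dagger$ is its adjoint and its \textbf{norm} is given by $\|f\|^2=\tr(f^\dagger f)\in\Q$.

\item\label{convu} A class $\alpha\in\cZ^r_\num(A)_\Q$ is an alternating tensor in $H(A)^{\otimes 2r}(r)$. The polarization turns it into an element $u_\alpha\in\cE_r(A)$, and we put $\|\alpha\|=\|u_\alpha\|$. For the comparison with the intersection product, see \cite[Lemma 5.3]{Anc}.

\item \textbf{Slopes} are those of crystalline $H^1$. They lie in $[0,1]$ and are symmetric about $1/2$.
\end{enumerate}

\section{Positivity and specialization}\label{secinputs}

This section recalls the known results on which the paper depends. It then shows that families of Hodge tensors reduce to families of algebraic tensors (Lemma \ref{reduction}).

\begin{theorem}\label{inputs}
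The following holds.
\begin{enumerate}
\item\label{tate} \cite{OAI1,Mil99,Kahn} Abelian varieties over $k$ satisfy the Tate conjecture. On them, rational and numerical equivalence coincide for cycles with rational coefficients. In particular numerical classes have well-defined realizations.
\item\label{positive} \cite{OAI1,Mil02} Abelian varieties over $k$ satisfy the standard conjecture of Hodge type. Hence $\|f\|^2>0$ for every nonzero algebraic $f$ \cite[Proposition 5.4]{Anc}.
\item\label{special} \cite{OAI2} Consider a Hodge class on an abelian variety over $\Qbar$ with good reduction. Its specializations in all realizations are the classes of a single algebraic cycle with rational coefficients on the reduction.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.2.1]{Kis}, \cite[Theorem 14.6]{BMS}, \cite{Bla}}]\label{comparison}
Over a finite extension of $W(k)[1/p]$, there is a $\Z_p$-linear tensor functor $D$ from Galois stable lattices in crystalline representations to finite free $W(k)$-modules, with $D(\Lambda)[1/p]=D_\crys(\Lambda[1/p])$.

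For an abelian variety with good reduction, the comparison isomorphism identifies $D(H^1_{\text{\'et}}(\Z_p))$ with the crystalline lattice of the reduction. It carries the $p$-adic realization of a Hodge tensor to its crystalline specialization.
\end{theorem}

\begin{lemma}\label{reduction}
Let $\cT$ be a normal flat $R$-scheme of finite type, carrying some abelian schemes. Let $t$ be a flat rational tensor on $\cT(\C)$ which is Hodge at every point. Suppose that its $\ell$-adic realizations are defined over $K$. Then $t$ specializes to a family of tensors on $\cT_k$.
\end{lemma}

\begin{proof}
Since $\cT$ is normal, each $\ell$-adic section extends from $\cT_K$ to $\cT$. Since $\cT$ is flat, each $y\in\cT(k)$ is the reduction of a point of $\cT(\overline R)$. By Theorem \ref{inputs}(\ref{special}), the stalks at $y$ are therefore the realizations of one algebraic tensor $t_y$.

The space $\cT(\C)$ has finitely many connected components, so some multiple $nt$ is integral in Betti cohomology. Then $nt_y$ is integral at every $\ell\neq p$. It is integral at $p$ by Theorem \ref{comparison}.
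\end{proof}

\begin{remark}\label{absolute}
Hodge classes on abelian varieties are absolutely Hodge \cite{Del}. Thus the hypothesis on $K$ always holds after a finite extension, which we make before choosing the model $\cT$.
\end{remark}

\begin{lemma}\label{proper}
To prove Theorem \ref{families} it is enough to prove the analogous statement for integral $u\in\cE_r(A_s)$ of bounded norm. One may moreover treat one Newton polygon at a time and allow $Y\to S$ to be proper instead of finite.
\end{lemma}

\begin{proof}
The map $\alpha\mapsto u_\alpha$ is a family on $S$, and so is its left inverse given by antisymmetrization. This proves the first assertion. Only finitely many Newton polygons occur on $S$, and we can take the disjoint union of the corresponding schemes.

Finally, let $Y\to Y'\to S$ be the Stein factorization of a proper morphism. The first map is proper and surjective with geometrically connected fibres. A section on $Y$ of a local system coming from $S$ thus descends to $Y'$, and so does a family.
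\end{proof}

\section{Changing the signature}\label{secsignature}

We now modify $A\otimes\cO_E$ by an isogeny of bounded degree so that its Hodge numbers sit at prescribed embeddings of $E$ (Proposition \ref{modification}).

From here to the end of Section \ref{sectwo} we fix a Newton polygon $\xi$. We may assume that $S$ is connected, so that the dimension $g$ and the degree of the polarization are constant.

\begin{notation}\label{notation}
Let $N$ be a common denominator of the slopes of $\xi$. Write the slopes as $a/N$, and let $c$ and $c+b$ be the smallest and largest values of $a$. Thus $w=b/N$ and $2c+b=N$.

Choose a totally real field of degree $N$ in which $p$ is inert, and an imaginary quadratic field in which $p$ splits. Let $E$ be their compositum. Then $p\cO_E=\fP\overline\fP$, and $\cO=\cO_{E,\fP}$ is unramified of degree $N$ over $\Z_p$. Let $\tau_i:E\to\Qbar$, for $i\in\Z/N$, be the embeddings which induce $\fP$, numbered so that Frobenius sends $\tau_i$ to $\tau_{i+1}$. The other embeddings are the $\overline\tau_i$.

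Let $A_E=\Hom_\Z(\cO_E,A)$, so that $H(A_E)=H(A)\otimes E$. We polarize it using the polarization of $A$ and a multiple of the form $\tr_{E/\Q}(x\overline y)$. Let $d$ be the prime-to-$p$ part of the degree of this polarization.
\end{notation}

\begin{definition}
Let $I,J\subset\Z/N$ be disjoint, with $|I|=b$ and $|J|=c$. We denote by $\cM(I,J)$ the moduli scheme over $R$ of abelian schemes of dimension $2gN$ with the following data: an action of $\cO_E$, a polarization of degree $d$ inducing complex conjugation on $E$, and a level structure. We require that the $\tau_i$-part of $\Fil^1H^1_\dR$ has rank $2g$ for $i\in J$ and rank $0$ for $i\notin I\cup J$.
\end{definition}

\begin{remark}\label{smooth}
The scheme $\cM(I,J)$ is smooth and of finite type over $R$. Indeed, the $p$-divisible group at a point is $X\times X^\vee$, where $X$ is its $\fP$-part. By Serre--Tate, deforming the point amounts to deforming $X$ with its $\cO$-action. This is unobstructed by Grothendieck--Messing.
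\end{remark}

\begin{proposition}\label{modification}
There are a proper morphism $P\to S$, a morphism $P\to\cM(I,J)_k$, and an $E$-linear quasi-isogeny over $P$, respecting polarizations, from $A_E$ to the universal abelian scheme $A'$. They can be chosen so that every $s\in S(k)$ with Newton polygon $\xi$ lifts to a point $x\in P(k)$ at which
\begin{equation}\label{split}
A'_x[\fP^\infty]\cong\prod_a X_a^{n_a}.
\end{equation}
Here $n_a$ is the multiplicity of the slope $a/N$, and $X_a$ is a $p$-divisible group of height $N$ and slope $a/N$ with an action of $\cO$.
\end{proposition}

\begin{proof}
Let $(V,\varphi)$ be the isocrystal over $k$ with Newton polygon $\xi$. On its part of slope $a/N$, choose a basis of vectors satisfying $\varphi^Nv=p^av$. Let $\Lambda_{a,0}$ be the lattice they span.

Order the set $I$. Put $\varepsilon_{a,i}=1$ if $i\in J$ or if $i$ is among the first $a-c$ elements of $I$, and put $\varepsilon_{a,i}=0$ otherwise. Define
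\begin{equation}\label{lattices}
\Lambda_{a,i+1}=p^{-\varepsilon_{a,i}}\varphi(\Lambda_{a,i}).
\end{equation}
Since $\sum_i\varepsilon_{a,i}=a$, we have $\Lambda_{a,N}=\Lambda_{a,0}$.

The isocrystal $V\otimes_{\Z_p}\cO$ is a sum of copies of $V$ indexed by the $\tau_i$, and its Frobenius maps the $i$-th copy to the next. By (\ref{lattices}), the lattice $\Lambda=\bigoplus_{a,i}\Lambda_{a,i}$ is stable under $\cO$, $\varphi$ and $p\varphi^{-1}$. The Hodge filtration is the kernel of $\varphi$ modulo $p$, so its $\tau_i$-part has dimension $\sum_an_a\varepsilon_{a,i}$. This is $2g$ for $i\in J$ and $0$ for $i\notin I\cup J$. The chosen bases split $\Lambda$ as in (\ref{split}).

Now let $A_s$ have Newton polygon $\xi$. Two isogenous $p$-divisible groups over $k$ are related by an isogeny whose degree is bounded in terms of their height (\cite{Man}, see also \cite{RZ}). Hence we can identify the isocrystal of $A_s$ with $V$ so that its lattice lies within a bounded distance of a fixed one.

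Replace the $\fP$-part of the crystalline lattice of $A_{E,s}$ by $\Lambda$, and its $\overline\fP$-part by the dual of $\Lambda$. We obtain an abelian variety $A'_x$ with an action of $\cO_E$ and a polarization of degree $d$. It comes with a quasi-isogeny $\rho:A_{E,s}\to A'_x$ such that $p^e\rho$ and $p^e\rho^{-1}$ are isogenies, with $e$ independent of $s$.

Let $P$ parametrize all pairs of points of $S$ and $\cM(I,J)_k$ together with an $E$-linear quasi-isogeny $\rho$ which respects polarizations and satisfies this bound. Such a point is determined by the subgroup scheme $\ker(p^e\rho)\subset A_E[p^{2e}]$, subject to closed conditions, and by a level structure. Hence $P$ is proper over $S$.
\end{proof}

\section{Tensor products of abelian schemes}\label{sectensor}

In this section and the next we suppose that $r\cdot w\leq1$, that is $rb\leq N$. We construct the auxiliary abelian scheme $B$.

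Choose pairwise disjoint subsets $I_1,\dots,I_r\subset\Z/N$ of size $b$. For each $j$ choose a subset $J_j$ of size $c$, disjoint from $I_j$. Put
\[
\cM=\cM(I_1,J_1)\times_R\dots\times_R\cM(I_r,J_r),
\]
and let $A_1,\dots,A_r$ be the universal abelian schemes on it.

\begin{proposition}\label{tensor}
There is a proper surjective morphism $\cT\to\cM$ carrying the following data:
\begin{enumerate}
\item a polarized abelian scheme $B$, with an action of $E$ by quasi-isogenies;
\item a family on $\cT_k$ of isomorphisms of $E$-algebras
\[
\theta:\End_E\big(H(B)\big)\xrightarrow{\ \sim\ }\End_E\big(H(A_1)\otimes_E\dots\otimes_EH(A_r)\big),
\]
which respect adjoints and whose inverses also form a family.
\end{enumerate}
\end{proposition}

Both sides are viewed as direct summands of tensor spaces, cut out by projectors coming from the action of $E$.

\begin{proof}
We first work over $\C$. Let $h_i$ be the number of indices $j$ such that $i\in J_j$. The $\tau_i$-part of $H(A_j)$ is of type $(1,0)$ if $i\in J_j$ and of type $(0,1)$ if $i\notin I_j\cup J_j$. An index $i$ belongs to at most one $I_j$. Hence the $\tau_i$-part of the tensor product has at most the two types
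\[
(h_i,\,r-h_i)\quad\text{and}\quad(h_i+1,\,r-h_i-1).
\]
Let $\chi$ be the Hodge structure of rank one over $E$ and of weight $1-r$ whose type at $\tau_i$ is $(-h_i,\,1-r+h_i)$. As $E$ is a CM field, $\chi$ has a polarization inducing complex conjugation on $E$. Then
\[
\mathbb H=H(A_1)\otimes_E\dots\otimes_EH(A_r)\otimes_E\chi
\]
is a variation of Hodge structure on $\cM(\C)$ of types $(1,0)$ and $(0,1)$. It is a summand of the tensor product over $\Q$, from which it inherits a lattice and a polarization. Since $\chi$ has rank one, $\End_E(\mathbb H)$ is the target of $\theta$, with the same adjoints.

Pass to a finite \'etale cover $T$ of $\cM_\C$ on which the lattice has a level structure. By Borel's theorem \cite{Bor}, the period map from $T$ to a moduli scheme $\mathcal A$ of polarized abelian varieties with level structure is algebraic. Thus $\mathbb H=H(B)$ for a polarized abelian scheme $B$ on $T$, and $\theta$ and $\theta^{-1}$ are flat Hodge tensors.

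The cover $T$ is defined over $\Qbar$. So is the period map, because it sends the Zariski dense set of CM points to CM points. We descend everything to $K$, including the $\ell$-adic realizations of $\theta$ (Remark \ref{absolute}).

Let $\cT$ be the normalization of $\cM\times_R\mathcal A$ in $T$. It is normal, flat and of finite type over $R$. The abelian scheme $B$ extends to it, and so does the action of $E$, by normality. Lemma \ref{reduction} gives the two families.

We check that $\cT\to\cM$ is proper by the valuative criterion. It suffices to consider a discrete valuation ring mapping to $\cM$ whose generic point is lifted to $T$. Inertia acts trivially on the $\ell$-adic cohomology of each $A_j$. By $\theta$ it acts trivially on $\End_E(H(B))$, so it acts on $H(B)$ through $(E\otimes\Q_\ell)^\times$. This action is also quasi-unipotent, hence finite. As $B$ has a level structure, it has good reduction. The point therefore extends to $\cM\times_R\mathcal A$, and then to $\cT$.

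Finally, the image of $\cT$ is closed and contains $\cM_K$, which is dense by Remark \ref{smooth}.
\end{proof}

\section{Short classes as endomorphisms}\label{secnarrow}

We combine the two previous sections, keeping their notation.

\begin{proof}[Proof of Theorem \ref{families} when $r\cdot w\leq1$]
We use Lemma \ref{proper}. Apply Proposition \ref{modification} to each pair $(I_j,J_j)$, and let $P_j$ be the resulting scheme. Put
\[
Q=(P_1\times_S\dots\times_SP_r)\times_{\cM}\cT .
\]
This scheme is proper over $S$, and its image contains every point with Newton polygon $\xi$. On $Q$ each $H(A_j)$ is identified with $H(A)\otimes E$, compatibly with polarizations. So $\theta$ becomes a family of isomorphisms
\[
\theta:\End_E\big(H(B)\big)\xrightarrow{\ \sim\ }\End\big(H(A)^{\otimes r}\big)\otimes E .
\]
Since $\theta^{-1}$ is a family, there is an integer $n\geq1$ such that $u\mapsto n\,\theta_x^{-1}(u\otimes1)$ preserves integrality for all $x\in Q(k)$.

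Let $A_s$ have Newton polygon $\xi$, and let $u\in\cE_r(A_s)$ be integral with $\|u\|\leq M$. Choose $x\in Q(k)$ above $s$ and put
\[
v=n\,\theta_x^{-1}(u\otimes1).
\]
This is an algebraic endomorphism of $H(B_x)$, hence it comes from $\End(B_x)\otimes\Q$. It preserves the $\ell$-adic and crystalline lattices, hence it is an endomorphism of $B_x$. As $\theta_x$ is an isomorphism of $E$-algebras respecting adjoints, we have
\begin{equation}\label{rosati}
\tr(v^\dagger v)=2Nn^2\|u\|^2\leq 2Nn^2M^2 .
\end{equation}

Let $Y$ be the scheme over $Q$ of $E$-linear endomorphisms $v$ of $B$ with $\tr(v^\dagger v)\leq 2Nn^2M^2$. This inequality bounds the degree of the graph of $v$, so $Y$ is of finite type. It is unramified over $Q$ by rigidity. It is proper over $Q$ because endomorphisms of abelian schemes extend over discrete valuation rings. On $Y$ consider the family
\[
u_y=\frac{1}{2Nn}\,(1\otimes\tr_{E/\Q})\big(\theta(v)\big).
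\]
By (\ref{rosati}), every $u$ as above is one of the $u_y$.
\end{proof}

\section{Two slopes}\label{sectwo}

We now suppose that $\xi$ has exactly two slopes, with no condition on $r$. (The case of one slope has $w=0$ and is already done.) After the isogeny of Section \ref{secsignature}, all algebraic tensors lift to characteristic zero. The lift we use is the canonical lift of Serre--Tate and Moonen \cite{Moo}.

Fix one pair $(I,J)$, and let $P$ and $A'$ be as in Proposition \ref{modification}. For a point $z$ of $\cM(I,J)$ put
\[
U(z)=\End_E\big(H(A'_z)\otimes_E\dots\otimes_EH(A'_z)\big)\qquad(r\text{ factors}).
\]

\begin{lemma}\label{canonical}
Let $z\in\cM(I,J)(k)$ be the image of a point constructed in Proposition \ref{modification}. Then $z$ lifts to a point $\tilde z\in\cM(I,J)(\overline R)$ such that every algebraic tensor in $U(z)$ is the specialization of a Hodge tensor in $U(\tilde z)$. If the former is integral, so is the latter.
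\end{lemma}

\begin{proof}
We have $A'_z[\fP^\infty]=X_c^g\times X_{c+b}^g$. Each $\tau_i$-part of the Dieudonn\'e module of $X_a$ has rank one, so its Hodge filtration lifts uniquely. Hence $X_a$ has a unique lift with its $\cO$-action. The product of these lifts and its dual define a lift $\tilde z$ of $z$.

Since $\End_\cO(X_a)=\cO$ and the two slopes differ, every $E$-linear endomorphism of $A'_z$ lifts. By Tate's theorem the lift has complex multiplication, so $\tilde z$ is defined over $\overline R$. Let $\pi$ be the Frobenius of a model of $A'_z$ over a finite field over which all algebraic tensors in $U(z)$ are defined. It lifts as well.

Let $U^\pi\subset U(\tilde z)$ be the commutant of $\pi$. We claim that it consists of Hodge tensors. If $i\notin I$, the $\tau_i$-part of $H(A'_{\tilde z})$ has a single Hodge type. If $i\in I$, then by (\ref{lattices}) its $(1,0)$-part is the sum of the eigenspaces of $\pi$ of the larger slope. In the tensor power, the $p$-adic valuation of an eigenvalue of $\pi$ counts the factors of the larger slope, so it determines the Hodge type at $\tau_i$. Thus $U^\pi$ has type $(0,0)$ at every $\tau_i$, and by conjugation at every $\overline\tau_i$. This proves the claim.

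By Theorem \ref{inputs}(\ref{special}), specialization embeds $U^\pi$ in the space of algebraic tensors of $U(z)$. By Theorem \ref{inputs}(\ref{tate}) the two spaces have the same dimension, so they are equal.

It remains to compare integral structures, and only the prime $p$ needs an argument. The $\fP$-part of the \'etale lattice is $\Lambda_0^g\oplus\Lambda_1^g$, where $\Lambda_0$ and $\Lambda_1$ are Galois stable of rank one over $\cO$. Its $r$-th tensor power over $\cO$ is a sum of blocks, the $j$-th block being a sum of copies of $\Lambda_0^{\otimes(r-j)}\otimes\Lambda_1^{\otimes j}$. An element of $U^\pi$ preserves each block. The block diagonal endomorphisms form a direct summand of the endomorphism lattice, on which the Galois group acts trivially. The same holds at $\overline\fP$ by duality.

On such a summand the functor $D$ of Theorem \ref{comparison} is extension of scalars from $\Z_p$ to $W(k)$. Hence crystalline integrality implies $p$-adic integrality.
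\end{proof}

\begin{proof}[End of the proof of Theorem \ref{families}]
The quasi-isogeny over $P$ identifies $U$ with $\End(H(A)^{\otimes r})\otimes E$. Choose $n\geq1$ such that $u\mapsto n(u\otimes1)\in U$ preserves integrality at all points of $P$. If $\|u\|\leq M$, then $n(u\otimes 1)$ has norm at most $M'=\sqrt{2N}\,nM$.

Let $T$ be the normalization of the space of integral Hodge tensors of norm at most $M'$ in the variation $U$ on $\cM(I,J)(\C)$. It is finite over $\cM(I,J)_\C$ by \cite{CDK}. Its components are connected Shimura varieties, so it descends to $K$. Let $\cT$ be the normalization of $\cM(I,J)$ in $T$. By Lemma \ref{reduction}, the tautological tensor gives a family $t$ on $\cT_k$.

Put $Y=P\times_{\cM(I,J)}\cT$, which is proper over $S$, and consider on it the family $u_y=(1\otimes\tr_{E/\Q})(t_y)/2Nn$.

Let $A_s$ have Newton polygon $\xi$, and let $u\in\cE_r(A_s)$ be integral with $\|u\|\leq M$. Take $x\in P(k)$ above $s$ as in Proposition \ref{modification}, with image $z$. By Lemma \ref{canonical}, the tensor $n(u\otimes1)$ lifts to a point of $T$ above $\tilde z$. As $\cT$ is finite over $\cM(I,J)$, this point reduces to a point of $\cT$ above $z$. Together with $x$ it gives $y\in Y(k)$ with $u_y=u$. We conclude by Lemma \ref{proper}.
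\end{proof}

\section{Arbitrary codimension}\label{secend}

We deduce Theorem \ref{main} from the case $r=2$ of Theorem \ref{families}, in its form for tensors. Two lemmas are needed. The first one is where positivity is essential.

Let $A$ be a polarized abelian variety of dimension $g$ over $k$. For $X\in\End(H(A))$, let $X_i$ denote $X$ acting on the $i$-th factor of $H(A)^{\otimes r}$. For $u\in\cE_r(A)$ consider the algebraic maps
\[
\delta_u:\End(H(A))\longrightarrow\End(H(A)^{\otimes r}),\qquad X\longmapsto\sum_{i=1}^r(X_iu-uX_i),
\]
and $q_u=\delta_u^\dagger\delta_u$. Using the polarization we view $q_u$ as an element of $\cE_2(A)$. If $u$ is integral, then $q_u$ has a denominator depending only on $r$ and on the degree of the polarization.

\begin{lemma}\label{covariant}
We have $\|q_u\|\leq8gr^2\|u\|^2$. In each $\ell$-adic realization, the kernel of $q_u$ is the Lie algebra of the stabilizer of $u$ in $\mathrm{GL}(H(A))$.
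\end{lemma}

\begin{proof}
Each of the $2r$ maps $X\mapsto X_iu$ and $X\mapsto uX_i$ has squared norm $2g\|u\|^2$. This follows from the identity $\sum_{a,b}e_{ba}e_{ab}=2g$ for elementary matrices. By Theorem \ref{inputs}(\ref{positive}) the triangle inequality applies, and gives
\[
\tr(q_u)=\|\delta_u\|^2\leq8gr^2\|u\|^2 .
\]

The algebra $\R[q_u]$ consists of self-adjoint elements, so its trace form is positive definite. It is therefore a product of copies of $\R$. For each of its idempotents $e$ we have $\tr(q_ue)=\|\delta_ue\|^2\geq0$. Hence $q_u$ is semisimple with nonnegative real eigenvalues, and $\|q_u\|^2=\tr(q_u^2)\leq\tr(q_u)^2$.

Now let $e\in\Q[q_u]$ be the projector onto the kernel of $q_u$. Then $\|\delta_ue\|^2=0$, so $\delta_ue=0$. Thus $q_u$ and $\delta_u$ have the same kernel in each realization. The kernel of $\delta_u$ is the Lie algebra in the statement.
\end{proof}

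\begin{lemma}\label{constant}
Let $Z$ be a smooth and geometrically connected variety over a finite field. Let $A\to Z$ be an abelian scheme with a level structure and with constant Newton polygon. Let $\mathbb W$ be a lisse $\ell$-adic subsheaf of $\End(H(A)^{\otimes r})$. If Frobenius acts on $\mathbb W$ with finite order at one closed point, then $\mathbb W$ is constant.
\end{lemma}

\begin{proof}
Fix an isomorphism $\Qbar_\ell\cong\Qbar_p$. It gives Newton polygons, at each closed point, for $\mathbb W$ and for the quotient $\mathbb W'$ of $\End(H(A)^{\otimes r})$ by $\mathbb W$.

Pull these sheaves back to a smooth curve. Their constituents have crystalline companions \cite{Abe}, to which Grothendieck's specialization theorem applies \cite{Katz}; see also \cite[\S1.3]{DK}. So each of the two polygons is generically constant and can only go up at special points, with fixed endpoints. When a polygon goes up, the sum of the squares of its slopes strictly decreases. The total of these sums for $\mathbb W$ and $\mathbb W'$ is constant, because the polygon of $A$ is. Hence both polygons are constant on the curve. Any two closed points of $Z$ lie on an irreducible curve, so all slopes of $\mathbb W$ are zero at every closed point.

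This holds for every choice of the isomorphism. The Frobenius eigenvalues on $\mathbb W$ are quotients of products of Weil numbers, of total weight zero, and we have shown that they are units above $p$. By Kronecker's theorem they are roots of unity. They are congruent to $1$ modulo the level, so they equal $1$.

Frobenius is semisimple on the cohomology of an abelian variety. It therefore acts trivially on $\mathbb W$ at every closed point, and we conclude by Chebotarev's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For the fibres with at most two slopes, normalize the scheme given by Theorem \ref{families}. It remains to treat the integral $u\in\cE_r(A_s)$ of bounded norm with $w(A_s)\leq1/2$.

By Lemma \ref{covariant}, the tensors $q_u\in\cE_2(A_s)$ have bounded norm, and they have a common denominator. By Section \ref{secnarrow} and Lemma \ref{proper}, they all occur in one family $(q_y)$ on a scheme $Y_1$ finite over $S$. After a finite \'etale cover we may suppose that $A$ has a level structure on $Y_1$. Divide $Y_1$ into finitely many smooth connected locally closed strata, on each of which the Newton polygon is constant.

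Consider one of our tensors $u$. Choose $y$ above $s$ with $q_y=q_u$, and let $Z$ be the stratum containing $y$. Descend $Z$, $A$, the polarization, the level structure, $y$ and $u$ to a finite field. Fix $\ell\neq p$.

The section $q$ is invariant under the geometric fundamental group of $Z$ and under the Frobenius $\pi$ at $y$. So it is defined over the finite field, and its kernel is a lisse subsheaf $\mathfrak h\subset\End(H(A))$. Let $\mathbb W\subset\End(H(A)^{\otimes r})$ be the subsheaf of tensors killed by $\mathfrak h$.

By Lemma \ref{covariant}, $\mathfrak h_y$ is the Lie algebra of the stabilizer of $u$. In particular $u\in\mathbb W_y$. As $\pi$ fixes $u$, a power of $\pi$ lies in the identity component of this stabilizer, and therefore acts trivially on $\mathbb W_y$. By Lemma \ref{constant}, the sheaf $\mathbb W$ is constant. Hence $u$ is fixed by $\pi_1(Z,y)$, for every $\ell\neq p$.

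Let $Y$ be the disjoint union of the normalizations of the closures of the strata. It is finite over $S$. Each stratum is a dense open subset of a component of $Y$, so its fundamental group surjects onto that of the component. Thus $Y$ has the required property.
\end{proof}

\begin{proof}[Proof of Corollary \ref{northcott}]
Let $Y$ be given by Theorem \ref{main}. Remove from $S$ the points where the Newton polygon is not the generic one, and the images of the components of $Y$ which do not dominate $S$. What is left is a dense open subset. A short class on it is fixed by the fundamental group of a normal variety which is finite and surjective over $S$. The image of this group has finite index in $\pi_1(S)$.
\end{proof}

\begin{remark}
In Theorem \ref{main}, a short class is fixed by $\pi_1(Y,y)$ and by a power of Frobenius. It therefore extends to a Tate class on the generic fibre over a component of $Y$. Suppose the Tate conjecture holds for these finitely many abelian varieties over function fields. Then, by specialization, the $\ell$-adic realizations of the short classes in the theorem are linear combinations of classes of subvarieties of bounded degree. We do not know how to bound the degrees unconditionally.
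\end{remark}

\appendix
\section{Examples}\label{examples}

The first two examples show that Corollary \ref{northcott} fails if the definition of a short class is weakened. In both, $S$ is a component of the ordinary locus of a modular curve with level structure, $C\to S$ is the universal elliptic curve, and $A=C\times_SC$. We identify $\End(C_s)\otimes\Q$ with a space of divisor classes on $A_s$. The $\ell$-adic monodromy is open in $\mathrm{SL}_2$, so only the scalars have finite orbit.

\begin{example}
For every $s$, a Frobenius $\pi_s$ of $C_s$ is an integral class which is not a scalar. Hence the bound on the norm cannot be dropped.
\end{example}

\begin{example}
For every $s$, the element $\pi_s/\overline\pi_s$ is not a scalar, and its norm is independent of $s$. It is integral at all $\ell\neq p$. Hence crystalline integrality cannot be dropped.
\end{example}

\begin{example}
Ancona constructs simple abelian fourfolds with slopes $1/4$ and $3/4$ which carry Tate classes of codimension two that are not generated by divisors \cite[Proposition A.1]{Anc}. These classes are algebraic by Theorem \ref{inputs}(\ref{tate}). On every CM lift of the fourfold they lie in a Hodge structure of type $(3,1),(1,3)$, so the complex theorem does not apply to them on such a lift. These fourfolds satisfy both slope conditions of Theorem \ref{families}.
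\end{example}

\end{document}
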